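\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Wolf's dichotomy for the large deviations of growing surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every local, monotone growth model of a Lipschitz surface in $d+1$ dimensions, the order of the large deviations of the height is determined by the signature of the Hessian of the growth velocity. With $n_+$ positive and $n_-$ negative eigenvalues, and non-degenerate noise, the upper and lower tails at time $t$ have logarithms of order $-t^{1+d-n_+}$ and $-t^{1+d-n_-}$. No exact solvability is used, and the general statement assumes no regularity of the velocity. In particular, all such models in the anisotropic KPZ class have the area-order tails of the Gaussian free field, and no such model in the isotropic class does.
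\end{abstract}

\section{Introduction}
We start with an example, obtained by deforming one of the interlacing particle systems of \cite{BF}.

\smallskip
\textbf{Growth model.} A surface is a function $h:\Z^2\to\Z$ whose values at neighbouring sites differ by exactly one. Fix $\mu\in[0,1)$. Each time step has two stages. In the first, all sites toss independent fair coins and simultaneously replace $h(x)$ by
\begin{equation}\label{shuffle}
\max\{h(x+e_1),h(x+e_2)\}\qquad\text{or}\qquad\min\{h(x),h(x+e_1+e_2)\}+1 .
\end{equation}
In the second, each local minimum is raised by $2$ with probability $\mu$, independently. We write $h_t$ for the surface after $t$ steps.

For $\mu=0$ this is domino shuffling \cite{EKLP}, recorded on one sublattice of heights. It is the parallel-update form of the blocking and pushing dynamics on interlacing particles \cite{N,BF}. Such dynamics produce determinantal point processes. Borodin and Ferrari \cite{BF} used this to prove Gaussian free field fluctuations. Kuan \cite{Ku} extracted a general criterion on the correlation kernel and applied it to the model with a reflecting wall of \cite{BK}. For $\mu>0$ we know of no determinantal formula and no explicit stationary measure.

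\smallskip
\textbf{Limit shape.} If $h_0(x)$ stays within a bounded distance of $\rho\cdot x$, then $h_t(0)/t$ converges to a \emph{velocity} $v_\mu(\rho)$. For shuffling it was computed by Zhang \cite{Z}. In our coordinates,
\begin{equation}\label{vzero}
v_0(\rho)=\frac{1+\rho_1+\rho_2}{2}-\frac1\pi\arcsin\Big(\sin\frac{\pi\rho_1}{2}\,\sin\frac{\pi\rho_2}{2}\Big),
\end{equation}
and $\det D^2v_0<0$ on $(-1,1)^2$.

Wolf \cite{W} predicted that the sign of this determinant divides all growth models in $2+1$ dimensions into two classes. If it is negative (the \emph{anisotropic} KPZ class), the surface should fluctuate like the Gaussian free field. If it is positive (the \emph{isotropic} class), it should not. The rigorous evidence for lattice models, such as \cite{BF,Ku,T}, comes from models with exact formulas or explicit stationary measures. In those proofs the sign of the determinant is computed afterwards and plays no role. Borodin and Toninelli \cite{BT} showed that the anisotropic sign is forced whenever the hydrodynamic equation preserves an Euler--Lagrange equation, which accounts for its appearance in the solvable examples.

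\smallskip
\textbf{Large deviations.} For the Gaussian free field, a bump of height $\delta t$ and width $t$ has probability $e^{-\Theta(t^2)}$, whichever its sign. We prove that this feature survives the loss of solvability.

\begin{theorem}\label{ExampleThm}
Let $\rho\in(-1,1)^2$ and $\sup_x|h_0(x)-\rho\cdot x|\le2$. For every sufficiently small $\delta>0$ there is $\mu_0>0$ with the following property. For each $\mu\in[0,\mu_0]$ there are $c,C>0$ such that, for all large $t$, both
\[
\Pb\big(h_t(0)\ge (v_\mu(\rho)+\delta)t\big)\quad\text{and}\quad \Pb\big(h_t(0)\le (v_\mu(\rho)-\delta)t\big)
\]
lie between $e^{-Ct^2}$ and $e^{-ct^2}$.
\end{theorem}

\textbf{Idea of proof and generalization.} The proof uses nothing about \eqref{shuffle} except locality, monotonicity and the shape of \eqref{vzero}. One may therefore ask whether the signature of the Hessian governs the large deviations of every growth model with the first two properties. It does, in every dimension.

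\begin{theorem}\label{IntroThm}
Consider a monotone growth model on $\Z^d$ (Definition \ref{Model}). Suppose that at all interior slopes its velocity $v$ is $C^2$ and $D^2v$ has $n_+$ positive and $n_-$ negative eigenvalues. Start from an interior slope $\rho$ at which the noise is non-degenerate. Then for all small $\delta>0$, as $t\to\infty$,
\begin{align*}
-\log\Pb\big(h_t(0)\ge (v(\rho)+\delta)t\big)&\asymp t^{1+d-n_+},\\
-\log\Pb\big(h_t(0)\le (v(\rho)-\delta)t\big)&\asymp t^{1+d-n_-}.
\end{align*}
\end{theorem}

For $d=2$ the orders are as follows.
\begin{center}
\begin{tabular}{lccc}
class & $(n_+,n_-)$ & upper tail & lower tail\\\hline
isotropic, convex $v$ & $(2,0)$ & $t$ & $t^3$\\
isotropic, concave $v$ & $(0,2)$ & $t^3$ & $t$\\
anisotropic & $(1,1)$ & $t^2$ & $t^2$\\
linear & $(0,0)$ & $t^3$ & $t^3$
\end{tabular}
\end{center}

Smoothness of $v$ can rarely be checked for a model that is not solvable, and our main result, Theorem \ref{Main}, does not assume it. For $d=2$ and non-degenerate noise it gives an unconditional alternative. Either no definite paraboloid touches the graph of $v$ at an interior point, and then both tails are at most $e^{-ct^2}$ at every slope. Or one does, and at that slope one of the tails is at least $e^{-Ct}$.

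We draw three consequences. The same upper bounds hold around the hydrodynamic limit from arbitrary initial data. A line of defects cannot affect the hydrodynamic limit of an anisotropic model. Finally, a stationary state with area-order large deviations forces $\det D^2v\le0$, which gives a microscopic counterpart of the explanation in \cite{BT}.

The orders $t$ and $t^{d+1}$ are familiar from first and last passage percolation \cite{Ke,S,DZ}. There the height solves a variational problem, so $v$ is convex or concave. For monotone models without such a formula, the general tool has been the martingale inequality, which gives $e^{-ct}$ for both tails; see \cite{GZ} and, for the variance, \cite{C}. To our knowledge the intermediate orders, and their link with the signature, are new.

Here is the mechanism. Suppose that $v$ is strictly concave along a $k$-dimensional space of slopes. A wedge opening in those $k$ directions then grows more slowly than the plane, except on its crease, which is a sheet of dimension $1+d-k$ in space-time. Slowing the noise on this one sheet lowers the surface, at a cost of order $t^{1+d-k}$. On the other hand, about $t^k$ parallel wedges fit above the surface, and an upward deviation has to break all of them. Each should cost order $t$, for a total of $t^{k+1}$.

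The second count resembles Kesten's use of disjoint tubes \cite{Ke}, but it has a gap. A wedge can also be broken away from its crease, and then a single accident breaks many wedges at once. Ruling this out takes the very estimate that we want to prove. We escape the circle by studying the true threshold $V(\rho)$ above which deviations cost $t^{k+1}$. The wedges show that $V$ satisfies a second-order differential inequality in the slope variable wherever $V>v$. A maximum principle then gives $V=v$. There is an analogy with the removability theorems of \cite{HL}, although we use none of their results.

Our results concern large deviations only. Wolf's prediction for typical fluctuations of general lattice models is not proved here. We also work in discrete time with finite range, so the continuous-time dynamics of \cite{BF,BK}, whose pushes have unbounded range, are not covered.

\smallskip
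\textbf{Outline of paper.} Section \ref{Statement} states the assumptions and the main theorem. Sections \ref{Det} and \ref{Prob} prove it. Section \ref{Example} proves Theorem \ref{ExampleThm}, and Section \ref{Consequences} derives the three consequences. Section \ref{Lemmas} contains three standard estimates that are used throughout and depend only on Section \ref{Statement} and the definitions in Section \ref{Det}.

\section{General Results}
\subsection{Statement of the Main Theorem}\label{Statement}
Fix $d\ge1$, constants $R,C_0\ge 1$, and a compact convex set $U\subset\R^d$ with non-empty interior, the set of allowed slopes. Call $f:\R^d\to\R$ \emph{$U$-Lipschitz} if $f(x')-f(x)\le\max_{p\in U}p\cdot(x'-x)$ for all $x,x'$.

The noise $\omega(x,t)$, $(x,t)\in\Z^d\times\Z$, is i.i.d.\ with values in a finite partially ordered set. This set has a least element $\bot$ and a greatest element $\top$, and both have positive probability.

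\begin{definition}\label{Model}
A \emph{monotone growth model} is a set $\HH$ of real functions on $\Z^d$ together with a rule
\[
h_{t+1}(x)=F\big(h_t(x+\cdot),\,\omega(x+\cdot,t)\big)
\]
having the following properties.
\begin{itemize}
\item $\HH$ is preserved by translations, by adding integers, and by the rule for every value of the noise. Each element of $\HH$ is within $C_0$ of a $U$-Lipschitz function on $\Z^d$, and conversely.
\item $F(h+1,\omega)=F(h,\omega)+1$ and $|F(h,\omega)-h(0)|\le C_0$.
\item If $h\le h'$ and $\omega\le\omega'$ on $\{|x|\le R\}$, then $F(h,\omega)\le F(h',\omega')$.
\end{itemize}
\end{definition}

Besides the model of the introduction, examples include the parallel-update versions of hypercube stacking and of restricted solid-on-solid growth.

The value $h_t(x)$ is determined by $h_s$ and the noise at times in $[s,t)$, within distance $R(t-s)$ of $x$. For two solutions with the same noise and any $\beta\in\R$,
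\begin{equation}\label{compare}
h_s\le h'_s+\beta\ \text{ within distance $R(t-s)$ of $x$}\quad\Longrightarrow\quad h_t(x)\le h'_t(x)+\beta+1 .
\end{equation}
Replacing $h$ by $-h$ and reversing the order on the noise gives another monotone growth model. We refer to this as \emph{reflection}.

For each $p\in U$ fix $h^p\in\HH$ within $C_0$ of $p\cdot x$. Let $h^p_{s,t}$ be the solution at time $t$ started from $h^p$ at time $s$, and put $h^p_t=h^p_{0,t}$. By Lemma \ref{Velocity} the velocity
\[
v(p)=\lim_{t\to\infty}\E h^p_t(0)/t
\]
exists and is $R$-Lipschitz on $U$. The same holds for the velocities $v^\bot\le v\le v^\top$ of the deterministic models with $\omega\equiv\bot$ and $\omega\equiv\top$. The noise is \emph{non-degenerate at} $\rho$ if $v^\bot(\rho)<v(\rho)<v^\top(\rho)$.

\begin{definition}
Let $w$ be continuous on $U$ and let $\rho$ be an interior point. The \emph{index} $\kappa_+(w;\rho)$ is the largest number of positive eigenvalues of $D^2\phi(\rho)$, over all $C^2$ functions $\phi$ such that $w-\phi$ has a local minimum at $\rho$. It is $0$ if there is no such $\phi$. Put $\kappa_-(w;\rho)=\kappa_+(-w;\rho)$, and let $\kappa_\pm(w)$ be the maximum of $\kappa_\pm(w;\rho)$ over interior points.
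\end{definition}

\begin{theorem}\label{Main}
Consider any monotone growth model.

\emph{(a)} Let $w$ be continuous on $U$ and let $\rho\in U$. If $w\ge v$ on $U$ and $a>w(\rho)$, there is $c>0$ such that, for all large $t$,
\[
\Pb\big(h^\rho_t(0)\ge at\big)\le\exp\big(-c\,t^{1+d-\kappa_+(w)}\big).
\]
If $w\le v$ on $U$ and $a<w(\rho)$, the same holds for $\Pb(h_t^\rho(0)\le at)$, with $\kappa_-(w)$.

\emph{(b)} Let $\rho$ be an interior point of $U$. If $v(\rho)<v^\top(\rho)$, there are $\delta,C>0$ such that, for all large $t$,
\[
\Pb\big(h^\rho_t(0)\ge (v(\rho)+\delta)t\big)\ge\exp\big(-C\,t^{1+d-\kappa_+(v;\rho)}\big).
\]
If $v(\rho)>v^\bot(\rho)$, the same holds for $\Pb(h_t^\rho(0)\le (v(\rho)-\delta)t)$, with $\kappa_-(v;\rho)$.
\end{theorem}

\begin{remark}
(1) The main case of (a) is $w=v$. Its exponent then matches that of (b) at every slope where the index is largest. Allowing a general $w$ makes (a) stable under small changes of the model.

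(2) If $v$ is $C^2$ near $\rho$, then $\kappa_\pm(v;\rho)$ are the numbers of positive and negative eigenvalues of $D^2v(\rho)$. So Theorem \ref{IntroThm} is a special case.

(3) Some non-degeneracy is needed in (b), because the definition allows a rule that ignores the noise.
\end{remark}

\subsection{Deterministic steps in proof of Theorem \ref{Main}}\label{Det}
A \emph{block} is a pair $(z,r)$, with \emph{apex} $z=(x,t)\in\Z^d\times\Z$ and \emph{depth} $r\in\Z_{\ge1}$. Given $\eps>0$ and a function $w$ on $U$, the block is \emph{$(w,\eps)$-good} if
\[
h^p_{t-r,t}(x)\le p\cdot x+(w(p)+\eps)r\qquad\text{for all }p\in U .
\]
A \emph{cube} of side $r$ is an element of the partition of $\Z^{d+1}$ into translates of $[0,r)^{d+1}$ by $r\Z^{d+1}$. It is \emph{$(w,\eps)$-bad} if it contains an apex $z$ for which $(z,r)$ is not $(w,\eps)$-good. This event depends only on the noise within sup-distance $Rr$ of the cube.

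We now build the wedges. Fix $\rho\in U$, a subspace $E\subset\R^d$ with orthogonal projection $\pi$, a vector $\xi\in\R^d$, and numbers $a\in\R$ and $\theta,\gamma,\eps>0$. For $b\in E$ and $W>0$ put
\[
y=y(x,t)=\pi(x+\xi t)-b,\qquad \jy=\sqrt{W^2+|y|^2},
\]
\[
\Psi_b(x,t)=\rho\cdot x+(a-\gamma/2)t+\theta\jy .
\]
With $q=\theta y/\jy\in E$ we have
\begin{equation}\label{gradients}
\nabla\Psi_b=\rho+q,\qquad\partial_t\Psi_b=a-\gamma/2+\xi\cdot q .
\end{equation}
The \emph{core} is the region $\jy<2W$. Everywhere $|q|\le\theta$, and outside the core $|q|\ge\theta/2$.

Suppose that $w_0,w_1$ are functions on $U$ such that, for all $q\in E$ and $p\in U$ with $|p-\rho-q|\le\eps/R$,
\begin{equation}\label{admissible}
\begin{aligned}
w_0(p)&\le a-\gamma/2+\xi\cdot q-4\eps&&\text{if }|q|\le\theta,\\
w_1(p)&\le a-\gamma/2+\xi\cdot q-4\eps&&\text{if }\theta/2\le|q|\le\theta .
\end{aligned}
\end{equation}
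Call a block \emph{safe} if it is $(w_0,\eps)$-good, or if its apex is outside the core and it is $(w_1,\eps)$-good.

\begin{lemma}\label{Step}
There are an integer $K\ge R$ and constants $\eta,r_0,C_1>0$, independent of $b$ and $W$, with the following property. Let $h$ be a solution, for any values of the noise, and put $D(x,t)=h_t(x)-\Psi_b(x,t)$. If $z=(x,t)$ and $r_0\le r\le\min(t,\eta\langle y(z)\rangle)$, then
\[
D(z)\le\max_{|x'-x|\le Kr}D(x',t-r)+C_1r\,\mathbf 1[(z,r)\text{ is not safe}].
\]
\end{lemma}
\begin{proof}
Write $\Psi=\Psi_b$, and let $D^*$ be the maximum on the right. Take $C_1=C_0+|a|+\gamma+\theta|\xi|$, so that $C_0+|\partial_t\Psi|\le C_1$. Then $D(z)\le D(x,t-r)+C_1r$ for every block. It remains to show that $D(z)\le D^*$ for a safe block.

Choose $K\ge R$ with $(K-1)\eps/R\ge C_1+\eps+1$. Then choose $\eta$ with $\eta(K+|\xi|)\le1/2$ and $\theta\eta(K+|\xi|)^2\le\eps$. The Hessian of $y\mapsto\jy$ has norm at most $1/\jy$. Between $z$ and $(x',t-r)$, where $|x'-x|\le Kr$, the variable $y$ changes by at most $(K+|\xi|)r\le\jy/2$. Taylor's formula therefore gives
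\begin{equation}\label{taylor}
h_{t-r}(x')\le D^*+\Psi(z)-r\,\partial_t\Psi(z)+\nabla\Psi(z)\cdot(x'-x)+\eps r .
\end{equation}

\textbf{Case 1.} Some $p\in U$ is within $\eps/R$ of $\nabla\Psi(z)$. For $|x'-x|\le Rr$ we may replace $\nabla\Psi(z)$ by $p$ in \eqref{taylor}, at the price of another $\eps r$. Let $w_i$ be the function that makes the block safe. Comparing $h$ with $h^p$ by \eqref{compare},
\[
h_t(x)\le D^*+\Psi(z)-r\,\partial_t\Psi(z)+2\eps r+(w_i(p)+\eps)r+C_0+1 .
\]
By \eqref{gradients} and \eqref{admissible}, $w_i(p)\le\partial_t\Psi(z)-4\eps$. So $D(z)\le D^*$ as soon as $\eps r\ge C_0+1$.

\textbf{Case 2.} There is no such $p$. By convexity there is a unit vector $n$ with $(\nabla\Psi(z)-p)\cdot n\ge\eps/R$ for all $p\in U$. Let $x'$ be a lattice point nearest to $x-(K-1)rn$. Since $h_{t-r}\in\HH$,
\[
h_t(x)\le C_0r+h_{t-r}(x')+\max_{p\in U}p\cdot(x-x')+2C_0 .
\]
Together with \eqref{taylor} this gives
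\[
D(z)\le D^*+\big(C_1+\eps-(K-1)\eps/R\big)r+C,
\]
where $C$ does not depend on $r$, $b$ or $W$. This is at most $D^*$ once $r\ge C$.
\end{proof}

Fix an integer $\ell\ge r_0$ and set $W=\ell/\eta$. Suppose that to each $z$ we assign a depth $r(z)$, a positive multiple of $\ell$ with $r(z)\le\eta\langle y(z)\rangle$. The constant choice $r(z)=\ell$ is always allowed.

Apply Lemma \ref{Step} repeatedly to the solution $h^\rho$, starting from $z_0=(0,T)$ and moving each time to a point where the maximum is attained. We get points $z_i=(x_i,t_i)$ with
\[
t_{i+1}=t_i-r_i,\qquad|x_{i+1}-x_i|\le Kr_i,\qquad r_i=r(z_i).
\]
Stop at the first $I$ with $t_I<r(z_I)$. Since $D(\cdot,0)\le C_0$,
\begin{equation}\label{unwind}
h^\rho_T(0)-\Psi_b(0,T)\le C_0+C_1t_I+C_1\sum_{i<I}r_i\,\mathbf 1[(z_i,r_i)\text{ is not safe}].
\end{equation}

Interpolate the points $z_i$ linearly, and keep the position constant at times before $t_I$. This is a $K$-Lipschitz path ending at $(0,T)$. The \emph{track} of such a path is the list of cubes of side $\ell$ that contain it at the non-negative times among $T,T-\ell,T-2\ell,\dots$. There are at most $(2K+3)^{dT/\ell}$ tracks, and each $z_i$ lies in a cube of the track.

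\subsection{Probabilistic steps in proof of Theorem \ref{Main}}\label{Prob}
We first use a single wedge to produce a downward deviation.

\begin{proposition}\label{Forcing}
Let $\dim E=m$. Suppose that $\rho+q\in U$ for all $q\in E$ with $|q|\le\theta$, and that for $q\in E$,
\begin{equation}\label{forcehyp}
\begin{aligned}
v^\bot(\rho+q)&\le a+\xi\cdot q-\gamma&&\text{if }|q|\le\theta,\\
v(\rho+q)&\le a+\xi\cdot q-\gamma&&\text{if }\theta/2\le|q|\le\theta .
\end{aligned}
\end{equation}
Then $\Pb(h_T^\rho(0)\le aT)\ge\exp(-CT^{1+d-m})$ for some $C$ and all large $T$.
\end{proposition}
\begin{proof}
The velocities are $R$-Lipschitz, so \eqref{admissible} holds with $w_0=v^\bot$, $w_1=v$ and $\eps=\gamma/10$. Take $b=\pi\xi T$ and $r(z)=\ell$, with $\ell$ a large constant. Let
\[
A=\big\{(x,t):\ 0\le t<T,\ \ |x|\le KT+R\ell,\ \ |y(x,t)|\le2W+(R+|\xi|)\ell\big\}.
\]
Then $|A|\le CT^{1+d-m}$. Let $\tilde\omega$ be the noise $\omega$ with its values on $A$ replaced by $\bot$. Its law is that of $\omega$ conditioned on an event of probability at least $\exp(-CT^{1+d-m})$.

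Consider \eqref{unwind} for the noise $\tilde\omega$. A block of the path with apex in the core sees only the symbol $\bot$. For large $\ell$ it is therefore $(v^\bot,\eps)$-good, by Lemma \ref{GoodBlocks} applied to the deterministic model. By monotonicity, any other block is safe unless its apex lies in a cube of side $\ell$ that is $(v,\eps)$-bad for $\omega$.

By Lemmas \ref{GoodBlocks} and \ref{Sparse} we can fix $\ell$ so that, with probability tending to one, no track contains more than $\gamma T/(4C_1\ell)$ such cubes. On this event \eqref{unwind} gives
\[
h^\rho_T(0)\le(a-\gamma/2)T+\theta W+C_0+C_1\ell+\gamma T/4\le aT
\]
for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(b)]
By reflection it is enough to treat the lower tail. Let $m=\kappa_-(v;\rho)$. If $m\ge1$, some $C^2$ function touches $v$ from above at $\rho$, with Hessian negative definite on a subspace $E$ of dimension $m$. Let $\xi$ be its gradient at $\rho$. Then for some $\lambda>0$,
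\[
v(\rho+q)\le v(\rho)+\xi\cdot q-\lambda|q|^2\qquad\text{for all small }q\in E .
\]
If $m=0$, this holds with $E=\{0\}$ and $\xi=0$.

Put $g=v(\rho)-v^\bot(\rho)>0$ and take $\theta$ small, with $(R+|\xi|)\theta\le g/2$. Then \eqref{forcehyp} holds with $2\gamma=\min(\lambda\theta^2/4,\,g/2)$ and $a=v(\rho)-\gamma$.
\end{proof}

We turn to part (a). Fix $k\in\{1,\dots,d\}$ and define the threshold
\[
V(p)=\inf\Big\{a:\ \text{for some }c>0,\ \ \Pb\big(h^p_t(0)\ge at\big)\le e^{-ct^{k+1}}\text{ for all large }t\Big\}.
\]
Clearly $v\le V\le C_0$. By \eqref{compare},
\begin{equation}\label{slopes}
|h^p_t(0)-h^{p'}_t(0)|\le R|p-p'|\,t+2C_0+1,
\end{equation}
so $V$ is $R$-Lipschitz on $U$. The next proposition is the heart of the paper.

\begin{proposition}\label{Key}
Let $\rho\in U$ satisfy $V(\rho)>v(\rho)$. Let $\phi$ be $C^2$ near $\rho$ in $\R^d$, and suppose that $V-\phi$ has a local maximum at $\rho$ relative to $U$. Then $D^2\phi(\rho)$ has fewer than $k$ negative eigenvalues.
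\end{proposition}
\begin{proof}
Suppose instead that $D^2\phi(\rho)$ is negative definite on a subspace $E$ of dimension $k$. We may assume $\phi(\rho)=V(\rho)$. Put $a=V(\rho)$, $\xi=\nabla\phi(\rho)$ and $g=a-v(\rho)$. Choose $\lambda,\theta>0$ such that:
\begin{itemize}
\item $V\le\phi$ on the part of $U$ within $2\theta$ of $\rho$;
\item $\phi(\rho+q)\le a+\xi\cdot q-\lambda|q|^2$ for $q\in E$ with $|q|\le\theta$;
\item $(R+|\xi|)\theta\le g/2$.
\end{itemize}
Let $\gamma=\min(\lambda\theta^2/4,\,g/2)$. For small $\eps$, condition \eqref{admissible} then holds with $w_0=v$ and $w_1=V$. Fix such an $\eps$, and with it the constants of Lemma \ref{Step}. We will show that for large $T$,
\begin{equation}\label{goal}
\Pb\big(h^\rho_T(0)\ge(a-\gamma/8)T\big)\le e^{-cT^{k+1}},
\end{equation}
which contradicts $a=V(\rho)$. The integer $\ell$ is fixed at the end of the proof, and $T$ is large in terms of $\ell$. The constants $C_2,c_2,c_3$ below depend on neither.

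\smallskip
\emph{Step 1: every wedge must be broken.} Let $b$ range over the points of a cubic grid of spacing $\ell$ in $E$ that satisfy $|b-\pi\xi T|\le\gamma T/(8\theta)$. Their number $n$ is comparable to $(T/\ell)^k$, with constants independent of $\ell$.

Put $\zeta=\gamma/(16C_1)$. For the wedge $\Psi_b$ use the depths $r(z)=2^j\ell$, where $j\ge0$ is the largest integer with
\begin{equation}\label{depths}
2^jW\le\langle y(z)\rangle\qquad\text{and}\qquad2^j\ell\le\zeta T .
\end{equation}
This choice is allowed, and if $j\ge1$ then $z$ is outside the core.

Call a cube of side $\ell$ \emph{bad} if it is $(v,\eps)$-bad. Call a cube of side $2^j\ell$, $j\ge1$, \emph{bad} if it is $(V,\eps)$-bad. If $(z,r(z))$ is not safe, then the cube of side $r(z)$ containing $z$ is bad. Give a cube $Q$ of side $r$ the weight $u(Q)=(r/\ell)^{k+1}$. Apply Lemma \ref{GoodBlocks} to $v$ with $s=1$, and to $V$ with $s=k+1$. For large $\ell$ we obtain
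\begin{equation}\label{badprob}
\Pb(Q\text{ is bad})\le e^{-c_3\ell u(Q)} .
\end{equation}

Assume that the event in \eqref{goal} occurs. For each $b$,
\[
\Psi_b(0,T)\le(a-\gamma/2)T+\theta W+\gamma T/8,
\]
so the left side of \eqref{unwind} is at least $\gamma T/4-\theta W$. Also $C_1t_I\le\gamma T/16$. Hence the path of each $b$ satisfies
\begin{equation}\label{eachb}
\sum_{i<I}r_i\,\mathbf 1[(z_i,r_i)\text{ is not safe}]\ge\frac{\gamma T}{8C_1}.
\end{equation}

\emph{Step 2: extracting independent cubes.} To each unsafe block of each of the $n$ paths, attach the bad cube of side $r_i$ that contains $z_i$. For a cube $Q$ of side $r$, let $Q^*$ be the set of sites within sup-distance $Rr$ of $Q$. Go through the attached cubes in order of decreasing side, and keep $Q$ if $Q^*$ is disjoint from $Q'^*$ for all cubes $Q'$ kept so far. Call the resulting family $\mathcal F$. Every unsafe block can be charged to some $Q'\in\mathcal F$ whose side $r'$ is at least $r_i$ and whose distance from $z_i$ is at most $C_2r'$.

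Fix $Q'$. The blocks of one path occupy disjoint time intervals. So the depths of those charged to $Q'$ add up to at most $C_2r'$, after increasing $C_2$.

We claim that at most $C_2(r'/\ell)^k$ paths charge anything to $Q'$. If $r'>\zeta T/2$, this follows from the bound on $n$. If $r'\le\zeta T/2$, the maximality of $j$ in \eqref{depths} is due to the first inequality there. So a charged block of the path $b$ has
\[
|\pi(x_i+\xi t_i)-b|\le\langle y(z_i)\rangle<2r_i/\eta\le2r'/\eta .
\]
This confines $b$ to a ball in $E$, determined by $Q'$, whose radius is a constant times $r'$. The claim follows.

The total depth charged to $Q'$ is thus at most $C_2^2\,\ell\,u(Q')$. Summing \eqref{eachb} over $b$ gives
\begin{equation}\label{total}
\sum_{Q\in\mathcal F}u(Q)\ge c_2\,nT/\ell .
\end{equation}

\emph{Step 3: counting.} The $n$ tracks can be chosen in at most $(2K+3)^{dnT/\ell}$ ways. Fix them. Each cube of $\mathcal F$ contains a cube of one of the tracks. So for each $j\ge0$ there are at most $2nT/\ell$ candidate cubes of side $2^j\ell$.

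For a given family with disjoint sets $Q^*$, the events that its cubes are bad are independent. If the family also satisfies \eqref{total}, then by \eqref{badprob} the probability that all of them are bad is at most
\[
e^{-c_2c_3nT/2}\prod_{Q\in\mathcal F}e^{-c_3\ell u(Q)/2}.
\]
The sum of the last product over all families of candidates is at most
\[
\prod_{\text{candidates }Q}\big(1+e^{-c_3\ell u(Q)/2}\big)\le\exp\Big(\frac{2nT}{\ell}\sum_{j\ge0}e^{-c_3\ell2^j/2}\Big)\le e^{nT/\ell}
\]
for large $\ell$. The probability in \eqref{goal} is therefore at most
\[
\exp\Big(nT\Big[\frac{1+d\log(2K+3)}{\ell}-\frac{c_2c_3}{2}\Big]\Big).
\]
Fix $\ell$ so large that the bracket is negative. Since $n$ is comparable to $(T/\ell)^k$, this proves \eqref{goal}.
\end{proof}

To finish we need the theorem on sums of Crandall and Ishii \cite[Theorem 3.2]{CIL}, in the following form. Let $f_1,f_2$ be continuous on compact sets $O_1,O_2\subset\R^d$. Suppose that $f_1(p)-f_2(p')-j|p-p'|^2$, where $j>0$, attains its maximum on $O_1\times O_2$ at $(\hat p,\hat p')$. Then there are symmetric matrices $X\le Y$ such that:
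\begin{itemize}
\item $X$ is a limit of Hessians $D^2\phi_i(p_i)$, where $p_i\to\hat p$ and $f_1-\phi_i$ has a local maximum at $p_i$ relative to $O_1$;
\item $Y$ is a limit of Hessians $D^2\psi_i(p_i')$, where $p'_i\to\hat p'$ and $f_2-\psi_i$ has a local minimum at $p'_i$ relative to $O_2$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Main}(a)]
By reflection it is enough to treat the upper tail. Put $k=d-\kappa_+(w)$. For $k=0$ the claim is contained in Lemma \ref{Velocity}. For $k\ge1$ we must show that $V\le w$. Suppose that $M=\max_U(V-w)>0$.

Fix an interior point $p_*$ of $U$. For small $\tau>0$ put
\[
w_\tau(p)=w\big(p_*+(1-\tau)(p-p_*)\big).
\]
This function is defined on a compact convex set $U_\tau$ whose interior contains $U$, and it has the same index as $w$. Choose $\tau$ so small that $V-w\ge M/2$ at every maximizer of $V+\tau|p|^2-w_\tau$ on $U$.

Let $(\hat p_j,\hat p'_j)$ maximize
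\[
V(p)+\tau|p|^2-w_\tau(p')-j|p-p'|^2\qquad\text{on }U\times U_\tau .
\]
Along a subsequence $j\to\infty$, both points converge to one such maximizer. So for some $j$ we have $V(\hat p_j)>w(\hat p_j)\ge v(\hat p_j)$, and $\hat p'_j$ is interior to $U_\tau$.

Take $X\le Y$ from the theorem on sums. By the definition of the index, $Y$ is a limit of matrices with at most $d-k$ positive eigenvalues. Hence $Y$, and therefore $X$, has at least $k$ non-positive eigenvalues. For large $i$, the function $\phi_i-\tau|p|^2$ then has a Hessian with at least $k$ negative eigenvalues at $p_i$. It touches $V$ from above there, up to an additive constant, and $V(p_i)>v(p_i)$. This contradicts Proposition \ref{Key}.
\end{proof}

\section{Specific Results}
\subsection{Shuffling with deposition}\label{Example}
We return to the model of the introduction. Let $\HH$ be the set of surfaces defined there, and let $U=[-1,1]^2$. Every surface extends to a $U$-Lipschitz function. Conversely, a $U$-Lipschitz function becomes a surface if we round it down at each $x$ to an integer with the parity of $x_1+x_2$.

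Both values in \eqref{shuffle} have parity opposite to that of $h(x)$, and the first is at most the second. So the output $h'$ of the first stage satisfies
\[
h'(x)\ge h(x+e_1)\ge h'(x+e_1)-1,\qquad h'(x+e_1)\ge h(x+e_1+e_2)\ge h'(x)-1,
\]
and likewise in the other direction. Hence $h'\in\HH$.

At a site chosen for deposition, the second stage replaces $h'(x)$ by one plus the minimum of $h'$ over the neighbours of $x$. Local minima are never adjacent, so the result is again in $\HH$. Both stages are monotone in the heights and in the coins. Thus Definition \ref{Model} holds with $R=C_0=3$. The noise takes values in $\{0,1\}^2$ if $\mu>0$, and in $\{0,1\}$ if $\mu=0$.

Evaluating \eqref{shuffle} on planes gives
\[
v^\bot_\mu(p)=\max(p_1,p_2),\qquad v^\top_\mu(p)\ge v_0^\top(p)=1+\min(0,p_1+p_2).
\]
By \eqref{vzero}, $\kappa_\pm(v_0;\rho)=1$ at all interior slopes. Moreover $v_0^\bot<v_0<v_0^\top$ in the interior. Indeed, $v_0^\bot$ is convex and $v_0^\top$ is concave, so equality at a point would make an affine function touch $v_0$ from one side. This is impossible when $\det D^2v_0<0$.

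\begin{lemma}\label{Continuity}
We have $0\le v_\mu-v_0\le\alpha(\mu)$ on $U$, where $\alpha(\mu)\to0$ as $\mu\to0$.
\end{lemma}
\begin{proof}
The first inequality holds by monotonicity. For the second, fix $\lambda>0$. Mark a cube of side $\ell$ in either of two cases: it is $(v_0,\lambda)$-bad when deposition is switched off, or one of its blocks of depth $\ell$ sees a deposition coin equal to $1$. By Lemma \ref{GoodBlocks}, the probability of a mark is as small as we like if we take first $\ell$ large and then $\mu$ small.

Fix $p\in U$. For $(x,t)$ in an unmarked cube, \eqref{compare} gives
\[
h_t(x)-p\cdot x\le\max_{|x'-x|\le R\ell}\big(h_{t-\ell}(x')-p\cdot x'\big)+(v_0(p)+\lambda)\ell+C_0+1 .
\]
In a marked cube the same holds with an extra $2C_0\ell$. Iterate from $(0,T)$ and apply Lemma \ref{Sparse} with $K=R$. This gives
\[
v_\mu(p)\le v_0(p)+\lambda+(C_0+1)/\ell+2C_0\lambda ,
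\]
and none of the choices depended on $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ExampleThm}]
Suppose that $\alpha=\alpha(\mu)<\delta$. Apply Theorem \ref{Main}(a) to the upper tail with $w=v_0+\alpha$, and to the lower tail with $w=v_0$. Both functions have indices equal to $1$, so both probabilities are at most $e^{-ct^2}$.

The proof of Theorem \ref{Main}(b), applied with $\mu=0$, gives a line $E$ and constants $\theta,\gamma_0$ for which \eqref{forcehyp} holds with $\gamma=\gamma_0$ and $a=v_0(\rho)-\gamma_0$. We may decrease $\gamma_0$ so that the reflected inequalities also hold, on another line, with $a=v_0(\rho)+\gamma_0$.

Let $\alpha<\delta\le\gamma_0/2$. By Lemma \ref{Continuity} and the formulas for $v_\mu^\bot$ and $v_\mu^\top$, both sets of inequalities hold for the model with parameter $\mu$, with the same values of $a$ and with $\gamma=\gamma_0/2$. These values of $a$ are at distance at least $\delta$ from $v_\mu(\rho)$. Proposition \ref{Forcing} and its reflection give the lower bounds $e^{-Ct^2}$.
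\end{proof}

\subsection{Initial data, defects and stationary states}\label{Consequences}
Let the model be general again. Extend $v$ to a Lipschitz function on $\R^d$. Given a $U$-Lipschitz $u_0$, let $u$ be the uniformly continuous viscosity solution of
\[
\partial_tu=v(\nabla u),\qquad u(\cdot,0)=u_0 .
\]
Let $h^{(N)}_0\in\HH$ be deterministic, with $N^{-1}h_0^{(N)}(\lfloor Nx\rfloor)\to u_0(x)$ locally uniformly. Put
\[
u_N(x,t)=N^{-1}h^{(N)}_{\lfloor Nt\rfloor}(\lfloor Nx\rfloor).
\]
Hydrodynamic limits with non-convex $v$ were studied in \cite{R,Z}. The next statement gives the order of the deviations from such a limit.

\begin{corollary}\label{Hydro}
For all $x\in\R^d$ and $t,\delta>0$ there is $c>0$ such that, for large $N$,
\[
\Pb\big(\pm(u_N(x,t)-u(x,t))\ge\delta\big)\le\exp\big(-cN^{1+d-\kappa_\pm(v)}\big).
\]
\end{corollary}
\begin{proof}
By reflection we take the upper sign. Let $\mathcal G_N(\alpha)$ be the event that all blocks $(z,r)$ with $|z|\le N/\alpha$ and $\alpha N\le r\le N/\alpha$ are $(v,\alpha)$-good. By Theorem \ref{Main}(a) and Lemma \ref{GoodBlocks}, it fails with probability at most $\exp(-c(\alpha)N^{1+d-\kappa_+(v)})$. It suffices to find $\alpha$ such that, for large $N$, the event $\mathcal G_N(\alpha)$ excludes the deviation. We use the argument of Barles and Souganidis \cite{BS}.

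If there is no such $\alpha$, there are $\alpha_i\to0$, $N_i\to\infty$ and noise configurations in $\mathcal G_{N_i}(\alpha_i)$ for which the deviation occurs. Along a subsequence, $u_{N_i}$ converges locally uniformly to a function $\bar u$ that is $U$-Lipschitz in space and Lipschitz in time. It satisfies $\bar u(\cdot,0)=u_0$ and $\bar u(x,t)\ge u(x,t)+\delta$.

Let a smooth $\psi$ touch $\bar u$ from above at a point $z$ with positive time coordinate. Then $p=\nabla\psi(z)\in U$. Fix a small $s>0$, and apply \eqref{compare} to the good block of depth $\lfloor sN_i\rfloor$ with apex $\lfloor N_iz\rfloor$. In the limit,
\[
\bar u(z)\le\psi(z)-s\,\partial_t\psi(z)+s\,v(p)+O(s^2).
\]
Hence $\partial_t\psi(z)\le v(p)$, so $\bar u$ is a viscosity subsolution. The comparison principle for uniformly continuous sub- and supersolutions gives $\bar u\le u$, a contradiction.
\end{proof}

\begin{corollary}\label{Defects}
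Let $\kappa=\max(\kappa_+(v),\kappa_-(v))$, and let $A_N\subset\Z^{d+1}$ be deterministic sets with $|A_N|=o(N^{1+d-\kappa})$. If the noise on $A_N$ is overwritten in any manner, then $u_N(x,t)$ still converges to $u(x,t)$ in probability.
\end{corollary}
\begin{proof}
The new solution lies between those obtained by writing $\bot$ and $\top$ on $A_N$. These have the law of the original solution conditioned on events of probability at least $e^{-C|A_N|}$. Now apply Corollary \ref{Hydro}.
\end{proof}

So in an anisotropic model no set of $o(N^2)$ sites in space-time has a macroscopic effect. In an isotropic model with non-degenerate noise, the proof of Proposition \ref{Forcing} exhibits a line of $O(N)$ sites that does.

\begin{corollary}\label{Stationary}
Let the noise be non-degenerate at an interior slope $\rho$. Suppose that there is a random $h_0\in\HH$, independent of the noise, such that the law of $h_t-h_t(0)$ does not depend on $t$. Suppose also that for each $\delta>0$ there is $c>0$ with
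\begin{equation}\label{volume}
\Pb\Big(\max_{|x|\le N}|h_0(x)-h_0(0)-\rho\cdot x|\ge\delta N\Big)\le e^{-cN^d}\qquad\text{for all large }N .
\end{equation}
Then $\kappa_\pm(v;\rho)\le1$. In particular, if $d=2$ and $v$ is twice differentiable at $\rho$, then $\det D^2v(\rho)\le0$.
\end{corollary}
\begin{proof}
By reflection it is enough to bound $m=\kappa_+(v;\rho)$. Let $\delta$ be given by Theorem \ref{Main}(b). Put $x_t=\lceil2Rt+1\rceil e_1$ and $N=\lceil4Rt\rceil$. The three events
\[
\max_{|x|\le N}|h_0(x)-h_0(0)-\rho\cdot x|\le\delta t/8,\qquad h^\rho_t(0)\ge(v(\rho)+\delta)t,
\]
\[
h^\rho_t(x_t)\le\rho\cdot x_t+(v(\rho)+\delta/4)t
\]
are independent. The first and third have probability tending to one, and the second has probability at least $\exp(-Ct^{1+d-m})$. When all three occur, \eqref{compare} gives
\[
h_t(x_t)-h_t(0)-\rho\cdot x_t\le-\delta t/4
\]
for large $t$. By stationarity and \eqref{volume}, this has probability at most $e^{-ct^d}$. Hence $1+d-m\ge d$.
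\end{proof}

Condition \eqref{volume} is the usual behaviour of a gradient Gibbs measure with strictly convex surface tension, such as a dimer measure \cite{CKP,Sh}. A monotone model with non-degenerate noise therefore cannot preserve such a measure at a slope where it is isotropic.

\section{Asymptotic Lemmas}\label{Lemmas}
\subsection{The velocity}
The following argument is standard; compare \cite{GZ}.

\begin{lemma}\label{Velocity}
The limit $v(p)$ exists and is $R$-Lipschitz on $U$. For each $p\in U$ and $\delta>0$ there is $c>0$ such that $\Pb(|h^p_t(0)-v(p)t|\ge\delta t)\le e^{-ct}$ for all large $t$.
\end{lemma}
\begin{proof}
Changing the noise at one time changes the surface by at most $2C_0$ after that step. By \eqref{compare}, it changes the surface by at most $2C_0+1$ at all later times. Azuma's inequality gives
\begin{equation}\label{azuma}
\Pb\big(|h^p_t(x)-\E h^p_t(x)|\ge\lambda\big)\le2e^{-c\lambda^2/t}.
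\end{equation}
Put $m_t=\E h^p_t(0)$. The function $h^p(x+\cdot)-p\cdot x$ is within $2C_0$ of $h^p$. So $h_t^p(x)-p\cdot x$ can be coupled to a copy of $h^p_t(0)$ with error at most $2C_0+1$. By \eqref{azuma} and a union bound, the variable
\[
\Delta=\max_{|x|\le Rs}|h^p_t(x)-p\cdot x-m_t|
\]
has $\E\Delta\le C(s+t)^{2/3}$. By \eqref{compare},
\[
|h^p_{t+s}(0)-h^p_{t,t+s}(0)-m_t|\le\Delta+C_0+1 .
\]
Hence $|m_{s+t}-m_s-m_t|\le C(s+t)^{2/3}$. The theorem of de Bruijn and Erd\H{o}s \cite{BE} says that $m_t/t$ converges whenever this error is bounded by $\varphi(s+t)$, with $\varphi$ increasing and $\sum\varphi(n)/n^2<\infty$. So $v(p)$ exists. The Lipschitz bound follows from \eqref{slopes}, and the tail bound from \eqref{azuma}.
\end{proof}

\subsection{Good blocks}
\begin{lemma}\label{GoodBlocks}
Let $w$ be $R$-Lipschitz on $U$ and let $s\ge1$. Suppose that for each $p\in U$ and $a>w(p)$ there is $c>0$ with $\Pb(h^p_t(0)\ge at)\le e^{-ct^s}$ for all large $t$. Then for each $\eps>0$ there is $c'>0$ such that, for all large $r$, every cube of side $r$ is $(w,\eps)$-bad with probability at most $e^{-c'r^s}$. In particular, the same bound holds for the probability that a given block of depth $r$ is not $(w,\eps)$-good.
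\end{lemma}
\begin{proof}
Take a finite $\eps/(8R)$-net of $U$. If $p'$ is a point of the net closest to $p$, then \eqref{compare} gives
\[
h^p_{t-r,t}(x)-p\cdot x\le h^{p'}_{t-r,t}(x)-p'\cdot x+\eps r/8+2C_0+1 ,
\]
and $w(p')\le w(p)+\eps/8$. So for large $r$, a block that is not good has
\[
h^{p'}_{t-r,t}(x)-p'\cdot x\ge(w(p')+2\eps/3)r
\]
for some $p'$ in the net. The left side can be coupled to $h_r^{p'}(0)$ with bounded error. The hypothesis and a union bound over the net and the $r^{d+1}$ apexes finish the proof.
\end{proof}

By Lemma \ref{Velocity}, the hypothesis always holds with $w=v$ and $s=1$. For a deterministic model, the conclusion means that all blocks of large depth are good.

The last lemma is a Peierls estimate of the kind used for greedy lattice animals \cite{CGGK}.

\begin{lemma}\label{Sparse}
For every $K$ and $\lambda>0$ there is $\alpha>0$ such that the following holds for all $\ell$. Suppose that each cube of side $\ell$ is marked with probability at most $\alpha$. Suppose also that the mark of a cube in the time layer $[i\ell,(i+1)\ell)$ depends only on the noise at times in $[(i-1)\ell,(i+1)\ell)$. Then, with probability tending to one as $T\to\infty$, no track contains more than $\lambda T/\ell$ marked cubes.
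\end{lemma}
\begin{proof}
A track has at most one cube in each layer. If more than $\lambda T/\ell$ of its cubes are marked, then at least half of these lie in layers of the same parity, and marks in distinct such layers are independent. Summing over tracks and over subsets of layers bounds the probability by
\[
(2K+3)^{dT/\ell}\,2^{T/\ell+1}\,\alpha^{\lambda T/(2\ell)},
\]
which tends to zero if $\alpha$ is small.
\end{proof}

\end{document}
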